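\documentclass[letterpaper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{xcolor}
\usepackage[colorlinks,citecolor=teal,linkcolor=teal,urlcolor=teal]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{conv}[thm]{Convention}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\Pp}{\mathbb P}
\newcommand{\sO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\bM}{\overline{\mathcal M}}
\newcommand{\NE}{\operatorname{NE}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Prin}{\operatorname{Prin}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\bal}{\mathrm{bal}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\bt}{\mathbf t}
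\newcommand{\fb}{\mathfrak b}
\newcommand{\GM}{\C^*}

\title{A degeneration formula for Givental's Lagrangian cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Mayer--Vietoris theorem for genus-zero Gromov--Witten theory. Consider a degeneration whose central fiber has simple normal crossings and arbitrary multiplicities. Points on the Lagrangian cones of the components glue to a point on the cone of the general fiber whenever they satisfy explicit linear matching conditions. It follows that the genus-zero invariants of the general fiber, with insertions from the total space, are determined by the absolute invariants of the components and classical cohomology.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
Two general tools are available in genus-zero Gromov--Witten theory. Givental's formalism \cite{Gi2} encodes all invariants of a target in a Lagrangian cone. In that language, quantum Lefschetz \cite{CG} and the mirror theorem for toric bundles \cite{Br} are linear operations: one multiplies the coefficients of a series by hypergeometric factors. The degeneration formula \cite{LR,IP,Li} cuts a target into simpler pieces. It is a sum over graphs, and its terms are relative invariants.

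Fan, Wu and You \cite{FWY} brought the two subjects closer. They showed that relative invariants also form a Lagrangian cone, once negative contact orders are included. The main use of relative invariants is gluing, so one would like to know how Lagrangian cones behave in a degeneration. This paper answers that question for every degeneration with simple normal crossings. The answer is again linear and hypergeometric, and it can be stated with absolute invariants only.

The guiding idea comes from \cite[Section 7.1]{FWY}, where an insertion of negative contact order is compared with a class pushed forward from the divisor. We apply this to the coefficients of a generating series. If a curve class is negative on several components of the central fiber, its coefficient is required to come from the intersection of those components. The classes that are negative on no component have degree zero on all of them. Their coefficients compute the invariants of the general fiber.

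Let us recall what is known. For a central fiber $D_1\cup D_2$, Maulik and Pandharipande \cite[Theorem 3]{MP} reconstruct the invariants of the general fiber from the absolute theories of $D_1$, $D_2$ and $D_1\cap D_2$. With more components, the degeneration formula belongs to logarithmic Gromov--Witten theory; see \cite{ACGS,Ra} and the recent splitting theorems in \cite{HHS}. There one sums over tropical curves, and the gluing takes place on punctured moduli spaces or on blow-ups of evaluation spaces. Maulik and Ranganathan \cite{MR} use this theory to reduce to the absolute theories of the strata. Our formula involves no tropical curves and no logarithmic, relative or rubber invariants. It also shows that in genus zero the Gromov--Witten theories of the intersections of components are not needed as input.

On the mirror side, Doran, Kostiuk and You \cite{DKY} found gluing formulas for the periods of toric complete intersections under Tyurin degenerations. Those formulas rest on known $I$-functions. Our theorem is a gluing rule for $I$-functions of arbitrary targets.

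The main tool is a comparison between the cone of a variety and the cone of a smooth divisor of arbitrary sign (Lemma \ref{lem:key}). For convex line bundles and nonnegative degrees this is quantum Lefschetz \cite{CG,KKP}; see also \cite{Ga,FTY}. Fan and Lee \cite{FL2} and J.~Wang \cite{Wa} used localization on auxiliary spaces to go beyond convexity. Our proof takes that strategy from them. It also uses the recursions of Givental, Brown and Fan--Lee \cite{Gi1,Br,FL1}. The auxiliary space is the deformation to the normal cone, as in Iritani's work on blow-ups \cite{Ir}.

The result has two limitations. It concerns genus zero only, whereas the degeneration formulas cited above hold in all genera. In particular, it does not address the higher-genus questions raised in \cite{FWY}. Also, the insertions must come from the total space, so vanishing cohomology is not covered.

\subsection{A summary of the paper}
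Let $\pi:X\to B$ be a surjective morphism from a smooth projective variety to a smooth projective curve. Let $Y$ be a general fiber, and let
\[
\pi^*(0)=m_1D_1+\dots+m_rD_r
\]
be a fiber whose support has simple normal crossings. Every projective degeneration over an algebraic curve takes this form after compactification and resolution. No base change is required. The paper is organized in four steps.

\begin{enumerate}
\item We recall Lagrangian cones and their hypergeometric modifications (Section \ref{sec:givental}).
\item We introduce series with coefficients in the cohomology of the strata (Definition \ref{def:strat}). We construct such series lying on the cones of all strata at once (Theorem \ref{thm:exist}).
\item We show that the cones of the components already control the cone of $X$ (Theorem \ref{thm:glue}). The degeneration formula follows (Theorem \ref{thm:main}). Examples are given in Sections \ref{sec:ex1} and \ref{sec:ex2}.
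\item Both steps depend on Lemma \ref{lem:key}, which is proved by localization in the Appendix.
\end{enumerate}

Here is the statement. For an integer $d$, put
\begin{equation}\label{eqn:b}
\fb_d(x)=
\begin{cases}
\prod_{0<c\le d}(x+cz)^{-1}&\text{if }d\ge0,\\[2pt]
\prod_{d<c<0}(x+cz)&\text{if }d<0.
\end{cases}
\end{equation}
Let $q^\gamma$ be a monomial in the Novikov variables and the insertion variables. Write $d_i(\gamma)$ for its degree on $D_i$, and let $N(\gamma)=\{i: d_i(\gamma)<0\}$. We call $\gamma$ \emph{balanced} if all $d_i(\gamma)$ vanish. For a set of indices $S$, put $D_S=\bigcap_{i\in S}D_i$. The cone of a variety $V$ is denoted by $\cL_V$, and its point with descendant input $\bt$ is denoted by $J_V(\bt)$.

\begin{thm}[= Theorem \ref{thm:main}]\label{thm:intro}
Let $\bt$ be a descendant input with coefficients in $H^*(X)[z]$, involving only balanced monomials. Consider points $I^i=\sum_\gamma I^i_\gamma q^\gamma\in\cL_{D_i}$, for $1\le i\le r$, with the following properties.
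\begin{enumerate}
\item If $\gamma\neq0$ is balanced, the polynomial part of $I^i_\gamma$ is $\bt_\gamma|_{D_i}$.
\item If $\gamma$ is not balanced, there is a class $I_\gamma\in H^*(D_{N(\gamma)})[z,z^{-1}]$ such that, for every $i$, the coefficient $I^i_\gamma$ is the pushforward to $D_i$ of
\[
I_\gamma|_{D_{N(\gamma)}\cap D_i}\cdot\prod_{j\ne i}\fb_{d_j(\gamma)}(D_j).
\]
\end{enumerate}
Such points exist. For any choice of them and any $\alpha\in H^*(X)$,
\[
\int_Y\alpha\cup J_Y(\bt|_Y)=\sum_{i=1}^r m_i\sum_{\gamma\ \mathrm{balanced}}q^\gamma\int_{D_i}\alpha\cup I^i_\gamma .
\]
\end{thm}

The theorem can be used in two ways. If candidates for the $I^i$ are known in closed form, it is a mirror theorem for $Y$. Otherwise, the proof of existence is a recursion which computes the invariants of $Y$ one monomial at a time. In Section \ref{sec:ex2} we run it by hand for a non-reduced degeneration of the cubic surface, and obtain the number of lines as $45-18$.

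Conditions (1) and (2) only involve classical cohomology. This has the following consequence.

\begin{cor}[= Corollary \ref{cor:determine}]
The genus-zero descendant invariants of $Y$, with insertions from $H^*(X)$ and curve classes recorded in $H_2(X,\Z)$, are determined by the genus-zero absolute invariants of $D_1,\dots,D_r$ and the cohomological data of the degeneration.
\end{cor}

\section{Givental formalism}\label{sec:givental}
This section fixes notation and recalls the facts about Lagrangian cones that we need.

\subsection{General theory}
Let $\pi:X\to B$ be a morphism of complex projective varieties, with $X$ smooth and connected. A curve is \emph{vertical} if $\pi$ contracts it. Let $\NE_\pi\subset H_2(X,\Z)$ be the monoid of classes of effective vertical curves. We set the Novikov variables of all other effective classes equal to zero. This is a ring homomorphism, because a sum of effective curves is vertical only if each summand is.

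Our ground monoid is
\[
M=\NE_\pi\times\Z_{\ge0}^s .
\]
For $\gamma=(\beta,a)$ we write $q^\gamma=Q^\beta u_1^{a_1}\cdots u_s^{a_s}$. The variables $u_1,\dots,u_s$ keep track of insertions. Fix an ample divisor $H$ on $X$ and put $|\gamma|=\int_\beta H+\sum a_i$. Only finitely many $\gamma$ have a given order $|\gamma|$, and only $\gamma=0$ has order zero.

\begin{conv}
Cohomology has complex coefficients. To include odd classes, one tensors with a Grassmann algebra and takes the even part. All maps below preserve parity, so we suppress this from the notation. A divisor or a line bundle, its first Chern class, and the restrictions of that class are denoted by the same letter.
\end{conv}

Let $V\subset X$ be a smooth closed subvariety, possibly disconnected or empty. A \emph{series on $V$} is an expression
\[
f=\sum_{\gamma\in M}f_\gamma q^\gamma,\qquad f_\gamma\in H^*(V)[z,z^{-1}],\qquad f_0=z.
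\]
We write $[f_\gamma]_+$ for the polynomial part in $z$, and $[f_\gamma]_-$ for the rest. An \emph{input} is a sum $\bt=\sum_{\gamma\ne0}\bt_\gamma q^\gamma$ with $\bt_\gamma\in H^*(V)[z]$. For an input $\bt$, put
\begin{equation}\label{eqn:J}
J_V(\bt)=z+\bt(z)+\sum_{\beta,n}\frac{Q^\beta}{n!}(\ev_0)_*
\left(\frac{\prod_{i=1}^n\ev_i^*\bt(-\psi_i)}{z-\psi_0}\cap[\bM_{0,n+1}(V,\beta)]^{\vir}\right).
\end{equation}
Here $\bM_{0,n+1}(V,\beta)$ is the union of the moduli spaces over all classes on $V$ with image $\beta\in\NE_\pi$. Unstable terms are omitted. The set $\cL_V$ of all series $J_V(\bt)$ is Givental's cone, with the sign of $z$ reversed.

Every term of the sum in \eqref{eqn:J} has $\beta\ne0$ or $n\ge2$. Therefore $f\in\cL_V$ if and only if, for every $\gamma\ne0$,
\begin{equation}\label{eqn:at}
[f_\gamma]_-=\Phi^V_\gamma\bigl([f_\delta]_+ : 0<|\delta|<|\gamma|\bigr),
\end{equation}
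where $\Phi_\gamma^V$ is the coefficient of $q^\gamma$ in that sum.

\begin{defn}
We say that $f$ \emph{lies on $\cL_V$ at $\gamma$} if \eqref{eqn:at} holds for this $\gamma$.
\end{defn}

Once the coefficients of lower order are given, there is a unique way to lie on $\cL_V$ at $\gamma$ with a prescribed polynomial part. We use this repeatedly.

\subsection{Twisted theory}\label{sec:twisted}
In this subsection $M$ may be any monoid with an order function as above, to which the vertical curve classes of $V$ are mapped additively with finite fibers.

Let $\lambda$ be the equivariant parameter of $\GM$. Let $N=L_1\oplus\dots\oplus L_k$ be a sum of line bundles on $V$, where $L_i$ has weight $\chi_i=\pm\lambda$. The \emph{twisted cone} $\cL_V^N$ is defined by \eqref{eqn:J} with two changes. The virtual class is divided by the equivariant Euler class of the index bundle of $N$, and the pushforward by $\ev_0$ is multiplied by $e(N)$. Inputs now have coefficients in $H^*(V)(\lambda)[\![z]\!]$. As before, the principal part at $z=0$ of a coefficient is determined by the earlier coefficients.

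For $n\in\Z$ we write
\[
(x)_n=\frac{\prod_{c\le n}(x+cz)}{\prod_{c\le0}(x+cz)} .
\]
Then $(x)_{m+n}=(x)_m\,(x+mz)_n$. For $n<0$ the expression $1/(x)_n$ is a polynomial divisible by $x$. In particular, $1/(0)_n$ equals $1/(n!z^n)$ for $n\geq0$ and vanishes for $n<0$.

A \emph{degree function} for a line bundle $L$ on $V$ is an additive map $\ell:M\to\Z$ which agrees with the degree of $L$ on vertical curves in $V$.

\begin{prop}\label{prop:modify}
Let $f\in\cL_V$, and let $\ell_i$ be a degree function for $L_i$.
\begin{enumerate}
\item Let $a\in\C[\![M]\!]$ have no constant term. Then $e^{a/z}f\in\cL_V$. If $a$ only involves monomials on which $\ell_1$ vanishes, then also
\[
\sum_\gamma e^{a(L_1/z+\ell_1(\gamma))}f_\gamma q^\gamma\in\cL_V .
\]
\item The following series, expanded at $z=0$, lies on $\cL_V^N$:
\[
\sum_\gamma\frac{f_\gamma\, q^\gamma}{\prod_{i=1}^k(L_i+\chi_i)_{\ell_i(\gamma)}} .
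\]
\end{enumerate}
\end{prop}

\begin{proof}
This is the argument of \cite{CG} and \cite[Theorem 4.6]{CCIT}. We recall it because our degree functions may be nonzero on auxiliary variables.

Let $\partial_i$ be the derivation $q^\gamma\mapsto\ell_i(\gamma)q^\gamma$, and put $\theta_i=L_i+z\partial_i$. By the divisor equation, $z^{-1}\theta_if$ belongs to the tangent space $T$ of $\cL_V$ at $f$. By \cite[Theorem 1]{Gi2}, we have $zT\subset T$ and $f\in zT$. Moreover, for $v\in T$ and a formal variable $\epsilon$, the point $f+\epsilon zv$ lies on the cone and has the same tangent space. Applying the divisor equation at this point gives $\theta_iT\subset T$.

Hence $z^{-1}\varphi(\theta,z)f\in T$ for every power series $\varphi$. The corresponding linear vector field is tangent to the cone. So $\exp(\varphi(\theta,z)/z)$ preserves the cone whenever the coefficients of $\varphi$ are topologically nilpotent and are killed by the derivations involved. The choices $\varphi=a$ and $\varphi=a\theta_1$ give (1).

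For (2), let $s_i(x)$ be a power series whose coefficients are formal variables. Let $G_i(x,z)$ be the series, defined by Bernoulli numbers and having a simple pole at $z=0$, which solves
\[
G_i(x+z,z)-G_i(x,z)=s_i(x+z).
\]
The quantum Riemann--Roch theorem \cite{CG} says that multiplication by $\exp(-\sum_iG_i(L_i,z))$ maps $\cL_V$ to the cone twisted by the bundles $L_i$ and the multiplicative classes $e^{s_i}$. The operator $\exp(\sum_iG_i(\theta_i,z))$ preserves $\cL_V$ by the previous paragraph. The composition multiplies $f_\gamma$ by
\[
\prod_i\frac{\prod_{c\le\ell_i(\gamma)}e^{s_i(L_i+cz)}}{\prod_{c\le0}e^{s_i(L_i+cz)}} .
\]
Each coefficient of the resulting identity is a polynomial in $e^{\pm s_i(0)}$ and the other coefficients of the $s_i$. We may thus specialize to $e^{s_i(x)}=(\chi_i+x)^{-1}$.
\end{proof}

\section{Series with values in the strata}\label{sec:strata}
In this section we compare the cones of all strata of a normal crossing divisor. The divisor need not be a fiber of $\pi$, and no positivity is assumed.

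\subsection{A smooth divisor}
Let $V\subset X$ be as above. Let $\iota:D\to V$ be a smooth divisor, possibly disconnected or empty. Fix a degree function $d:M\to\Z$ for $\sO_V(D)$.

\begin{defn}\label{def:related}
A series $f$ on $V$ and a series $g$ on $D$ are \emph{related at $\gamma$} if
\begin{equation}\label{eqn:related}
\begin{aligned}
g_\gamma&=\iota^*f_\gamma\cdot\fb_{d(\gamma)}(D)^{-1}&&\text{when }d(\gamma)\ge0,\\
f_\gamma&=\iota_*\bigl(g_\gamma\cdot\fb_{d(\gamma)}(D)\bigr)&&\text{when }d(\gamma)<0.
\end{aligned}
\end{equation}
\end{defn}

Thus one of the two coefficients determines the other, and the sign of $d(\gamma)$ says which. The next lemma says that the equation of the cone is inherited in the same direction.

\begin{lem}\label{lem:key}
Let $\gamma\ne0$. Suppose that, at every $\delta$ with $0<|\delta|<|\gamma|$, the series $f$ and $g$ are related and lie on $\cL_V$ and $\cL_D$. Suppose also that they are related at $\gamma$.
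\begin{enumerate}
\item If $d(\gamma)\ge0$ and $f$ lies on $\cL_V$ at $\gamma$, then $g$ lies on $\cL_D$ at $\gamma$.
\item If $d(\gamma)<0$ and $g$ lies on $\cL_D$ at $\gamma$, then $f$ lies on $\cL_V$ at $\gamma$.
\end{enumerate}
\end{lem}

The proof is given in the Appendix.

\subsection{Normal crossing divisors}
Let $D_1,\dots,D_r$ be smooth divisors on $X$ with simple normal crossings. For $S\subset\{1,\dots,r\}$, the stratum $D_S$ is smooth of codimension $|S|$ or empty. We put $D_\emptyset=X$. Fix a degree function $d_i$ for each $\sO_X(D_i)$, and let
\[
N(\gamma)=\{i:d_i(\gamma)<0\}.
\]

\begin{defn}\label{def:strat}
A \emph{stratified series} $I$ is a collection of classes
\[
I_\gamma\in H^*(D_{N(\gamma)})[z,z^{-1}],\qquad\gamma\in M,\qquad I_0=z.
\]
Its \emph{trace on $D_S$} is the series $I^S$ on $D_S$ with coefficients
\begin{equation}\label{eqn:trace}
I^S_\gamma=\bigl(D_{S\cup N(\gamma)}\hookrightarrow D_S\bigr)_*
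\Bigl(I_\gamma|_{D_{S\cup N(\gamma)}}\cdot\prod_{j\notin S}\fb_{d_j(\gamma)}(D_j)\Bigr).
\end{equation}
We abbreviate $I^{\{i\}}$ to $I^i$.
\end{defn}

\begin{lem}\label{lem:traces}
If $i\notin S$, then $I^S$ and $I^{S\cup\{i\}}$ are related at every $\gamma$, for the divisor $D_{S\cup\{i\}}\subset D_S$ and the degree function $d_i$.
\end{lem}

\begin{proof}
The products in \eqref{eqn:trace} for $S$ and for $S\cup\{i\}$ differ by the factor $\fb_{d_i(\gamma)}(D_i)$. Suppose that $d_i(\gamma)\ge0$. Then $D_{S\cup N(\gamma)}$ and $D_{S\cup\{i\}}$ meet transversally in $D_S$. Restriction to the latter commutes with pushforward from the former, which gives the first line of \eqref{eqn:related}. Suppose that $d_i(\gamma)<0$. Then $i\in N(\gamma)$, so both traces are pushed forward from the same stratum. The projection formula gives the second line.
\end{proof}

\begin{thm}\label{thm:exist}
For every $\gamma\ne0$, choose $\bt_\gamma\in H^*(D_{N(\gamma)})[z]$. There is a unique stratified series $I$ such that
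\[
I^S\in\cL_{D_S}\ \text{ for all }S,\qquad
\bigl[I_\gamma^{N(\gamma)}\bigr]_+=\bt_\gamma\ \text{ for all }\gamma\neq0 .
\]
\end{thm}

\begin{proof}
We use induction on $|\gamma|$. Suppose that $I_\delta$ has been constructed for $|\delta|<|\gamma|$, and that all traces lie on their cones at these $\delta$. Write $N=N(\gamma)$. We have
\[
I_\gamma^N=I_\gamma\prod_{j\notin N}\fb_{d_j(\gamma)}(D_j).
\]
These factors are invertible in $H^*(D_N)[z,z^{-1}]$. So the conditions on $I^N$ at $\gamma$ hold for exactly one $I_\gamma$, namely
\begin{equation}\label{eqn:recursion}
I_\gamma=\Bigl(\bt_\gamma+\Phi^{D_N}_\gamma\bigl([I^N_\delta]_+:0<|\delta|<|\gamma|\bigr)\Bigr)\prod_{j\notin N}(D_j)_{d_j(\gamma)} .
\end{equation}

It remains to check the other traces. Call $S$ \emph{good} if $I^S$ lies on $\cL_{D_S}$ at $\gamma$. The set $N$ is good. By Lemmas \ref{lem:traces} and \ref{lem:key}(1), adding an index $i\notin N$ to a good set gives a good set. By Lemmas \ref{lem:traces} and \ref{lem:key}(2), so does removing an index $i\in N$. Every subset is reached from $N$ by these two operations.
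\end{proof}

\section{The degeneration formula}\label{sec:degeneration}

\subsection{Gluing the cones of the components}
Keep the notation of Section \ref{sec:strata}. Assume from now on that there are positive integers $m_i$ with
\begin{equation}\label{eqn:nonpositive}
\sum_{i=1}^rm_id_i(\gamma)\le0\qquad\text{for all }\gamma\in M.
\end{equation}
We call $\gamma$ \emph{balanced} if $d_i(\gamma)=0$ for all $i$. By \eqref{eqn:nonpositive}, this is equivalent to $N(\gamma)=\emptyset$. The \emph{balanced part} $f_\bal$ of a series $f$ is the sum of its terms with balanced exponent. An input is balanced if it equals its balanced part.

\begin{defn}\label{def:datum}
Let $\bt$ be a balanced input on $X$. A \emph{gluing datum for $\bt$} is a collection of points $I^i\in\cL_{D_i}$, for $1\le i\le r$, satisfying the following conditions.
\begin{enumerate}
\item If $\gamma\ne0$ is balanced, then $[I^i_\gamma]_+=\bt_\gamma|_{D_i}$ for all $i$.
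\item If $\gamma$ is not balanced, there is a class $I_\gamma\in H^*(D_{N(\gamma)})[z,z^{-1}]$ such that every $I^i_\gamma$ is given by \eqref{eqn:trace} with $S=\{i\}$.
\end{enumerate}
\end{defn}

The definition mentions neither the cone of $X$ nor the cones of the deeper strata. The negative parts of the balanced coefficients are not required to be compatible in any way. Their compatibility is part of the next theorem.

\begin{thm}\label{thm:glue}
Gluing data exist for every balanced input $\bt$ on $X$. Given a gluing datum, there is a point $f\in\cL_X$ with the following properties.
\begin{enumerate}
\item If $\gamma\ne0$ is balanced, then $[f_\gamma]_+=\bt_\gamma$ and $f_\gamma|_{D_i}=I^i_\gamma$ for all $i$.
\item If $\gamma$ is not balanced, then $f_\gamma$ is given by \eqref{eqn:trace} with $S=\emptyset$.
\end{enumerate}
\end{thm}

\begin{proof}
Apply Theorem \ref{thm:exist} with the given $\bt_\gamma$ for balanced $\gamma$, and with $\bt_\gamma=0$ otherwise. For balanced $\gamma$ we have $I^i_\gamma=I^\emptyset_\gamma|_{D_i}$. Hence the traces $I^i$ form a gluing datum.

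Now start from an arbitrary gluing datum. We construct $f_\gamma$ by induction on $|\gamma|$, so that $f$ lies on $\cL_X$ at $\gamma$ and is related to every $I^i$ at $\gamma$.

Suppose that $\gamma$ is not balanced. Define $f_\gamma$ by (2). The computation in Lemma \ref{lem:traces} shows that $f$ is related to every $I^i$ at $\gamma$. There is an index $i$ with $d_i(\gamma)<0$. Since $I^i\in\cL_{D_i}$, Lemma \ref{lem:key}(2) shows that $f$ lies on $\cL_X$ at $\gamma$.

Suppose that $\gamma\neq0$ is balanced. Let $f_\gamma$ be the unique coefficient with polynomial part $\bt_\gamma$ for which $f$ lies on $\cL_X$ at $\gamma$. Fix $i$, and let $g$ be the series obtained from $I^i$ by replacing $I^i_\gamma$ with $f_\gamma|_{D_i}$. As $d_i(\gamma)=0$, the series $f$ and $g$ are related at $\gamma$. By Lemma \ref{lem:key}(1), $g$ lies on $\cL_{D_i}$ at $\gamma$. So does $I^i$. The two series have the same coefficients of lower order and the same polynomial part at $\gamma$. Therefore $f_\gamma|_{D_i}=I^i_\gamma$.
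\end{proof}

\begin{rmk}
Theorem \ref{thm:glue} also applies when $\pi$ is a resolution of singularities and $-\sum m_iD_i$ is an exceptional, relatively ample divisor. It then produces points on the cone for the contracted curve classes out of the cones of the exceptional components.
\end{rmk}

\subsection{The general fiber}
Now let $B$ be a smooth projective curve, let $\pi$ be surjective, and suppose that $\pi^*(0)=\sum m_iD_i$. Let $Y$ be a smooth fiber over another point. We take $d_i(\beta,a)=\int_\beta D_i$. Then \eqref{eqn:nonpositive} holds with equality.

\begin{thm}\label{thm:main}
Let $\bt$ be a balanced input on $X$. Gluing data for $\bt$ exist. For any gluing datum $(I^i)$ and any $\alpha\in H^*(X)$,
\begin{equation}\label{eqn:main}
\int_Y\alpha\cup J_Y(\bt|_Y)=\sum_{i=1}^rm_i\int_{D_i}\alpha\cup I^i_\bal .
\end{equation}
More precisely, $J_Y(\bt|_Y)$ and all the $I^i_\bal$ are restrictions of one series on $X$.
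\end{thm}

\begin{proof}
Let $f=J_X(\bt')$ be the point given by Theorem \ref{thm:glue}. A connected vertical curve lies in a single fiber. So $\bM_{0,n+1}(X,\beta)$ maps to $B$, and $\bM_{0,n+1}(Y,\beta)$ is a fiber of this map. Its virtual class is the Gysin pullback of the virtual class of $\bM_{0,n+1}(X,\beta)$. Indeed, $\pi$ is smooth near $Y$, and the pullback of $T_B$ to a vertical curve of genus zero is trivial and has no $H^1$. Gysin pullback commutes with proper pushforward, so
\[
f|_Y=J_Y(\bt'|_Y).
\]
If $\gamma$ is not balanced, then $f_\gamma$ is pushed forward from a subvariety of the central fiber. It therefore restricts to zero on $Y$. Hence $\bt'|_Y=\bt|_Y$, and
\[
f_\bal|_Y=J_Y(\bt|_Y),\qquad f_\bal|_{D_i}=I^i_\bal .
\]
Formula \eqref{eqn:main} follows from the equality $[Y]=\sum m_i[D_i]$ in $H^2(X)$.
\end{proof}

By the \emph{cohomological data} of the degeneration we mean the rings $H^*(D_S)$, including $H^*(X)$, with their integrals, restriction maps and Gysin maps. We also include the monoid $\NE_\pi$, the functions $d_i$, and the maps sending curve classes of the $D_i$ to $\NE_\pi$.

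\begin{cor}\label{cor:determine}
Let $\alpha_0,\dots,\alpha_n\in H^*(X)$ and $\beta\in\NE_\pi$. The invariants
\[
\sum_{\beta'\mapsto\beta}\bigl\langle\psi^{k_0}\alpha_0,\dots,\psi^{k_n}\alpha_n\bigr\rangle^Y_{0,\beta'}
\]
are determined by the cohomological data and the genus-zero absolute invariants of $D_1,\dots,D_r$.
\end{cor}

\begin{proof}
Take $\bt=\sum_{i=1}^nu_i\alpha_i(-z)^{k_i}$ and $\alpha=\alpha_0$. The invariant is the coefficient of $Q^\beta u_1\cdots u_nz^{-k_0-1}$ on the left of \eqref{eqn:main}. The set of gluing data for $\bt$ is defined in terms of the listed information. It is nonempty, and any of its elements computes the right-hand side.
\end{proof}

By Deligne's global invariant cycle theorem, the insertions allowed here are exactly the classes on $Y$ fixed by the monodromy of the family.

The series with a point insertion is the one that mirror symmetry interprets as a period. It can be read from any single stratum.

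\begin{cor}\label{cor:period}
Let $I$ be the stratified series of Theorem \ref{thm:exist} with all $\bt_\gamma=0$. For any $S$ and any point of $D_S$, the restriction of $I^S_\bal$ to that point equals
\[
z+\sum_{\beta\ne0}Q^\beta\Bigl\langle\frac{\pt}{z-\psi}\Bigr\rangle^Y_{0,\beta}.
\]
\end{cor}

\begin{proof}
The trace $I^\emptyset$ is the point $f$ in the proof of Theorem \ref{thm:main}. Thus $J_Y(0)$ and $I^S_\bal$ are both restrictions of $I^\emptyset_\bal$. Since $X$ is connected, they have the same restriction to a point.
\end{proof}

For a Tyurin degeneration, take $S=\{1,2\}$. The period of $Y$ is then the constant term, in the variable recording $d_1$, of a period of the double locus. Compare the gluing formulas of \cite{DKY}.

\subsection{Two components}\label{sec:ex1}
Suppose that $r=2$. Then $N(\gamma)$ has at most one element. Let $\iota_i:D_1\cap D_2\to D_i$ be the inclusions. The gluing datum constructed in Theorem \ref{thm:glue} is computed by the following rules, which only use $D_1$ and $D_2$.
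\begin{itemize}
\item If $d_1(\gamma)<0$, then $I^1_\gamma$ has no polynomial part and is given by \eqref{eqn:at} on $D_1$. The other coefficient is
\begin{equation}\label{eqn:two}
I^2_\gamma=(\iota_2)_*\iota_1^*I^1_\gamma\cdot\prod_{d_1(\gamma)<c<0}(D_1+cz)\prod_{0<c\le d_2(\gamma)}(D_2+cz).
\end{equation}
\item If $d_2(\gamma)<0$, the roles of the two components are exchanged.
\item If $\gamma$ is balanced, then $I^i_\gamma$ has polynomial part $\bt_\gamma|_{D_i}$. Its negative part is given by \eqref{eqn:at} on $D_i$.
\end{itemize}
The polynomial part of \eqref{eqn:two} serves as a descendant insertion on $D_2$ in all later steps.

\begin{ex}
Let $X$ be the blow-up of $\Pp^1\times\Pp^1$ at a point, so that $Y=\Pp^1$ breaks into two $(-1)$-curves. For $\gamma=a[D_1]+b[D_2]$ we have $d_1=b-a=-d_2$. Choose $h_1,h_2\in H^2(X)$ with $h_i\cdot D_j=\delta_{ij}$. Let $I_\gamma$ be the restriction of $z/\bigl((h_1)_a(h_2)_b\bigr)$. Writing $h$ for the point class of $D_1$, we get
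\[
I^1=z\sum_{a,b\ge0}\frac{q_1^aq_2^b}{(h)_a\,(h)_{a-b}\,b!z^b}
=z\sum_{a\ge0}(1+q_2)^{h/z+a}\frac{q_1^a}{(h)_a^2}.
\]
This lies on $\cL_{D_1}$ by the known $J$-function of $\Pp^1$ and Proposition \ref{prop:modify}(1). The same holds for $I^2$, so we have a gluing datum for $\bt=0$. Its balanced terms give $z\sum_a(q_1q_2)^a/(h)_a^2$ on $Y$, as they should.
\end{ex}

\subsection{An example: lines on the cubic surface}\label{sec:ex2}
Let $C\subset\Pp^2$ be the smooth cubic curve $F(x_0,x_1,x_2)=0$. The surfaces $F=tx_3^3$ in $\Pp^3$ degenerate at $t=0$ to the cone over $C$. Blow up the vertex in the total space, and compactify over $t=\infty$. The central fiber becomes $D_1+3D_2$. Here $D_1$ is a ruled surface over $C$, and $D_2=\Pp^2$. They meet along $C$, which has self-intersection $-3$ on $D_1$.

Let $\phi$ be the fiber class of $D_1$, and let $\ell$ be the class of a line in $D_2$. Then
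\[
(d_1,d_2)(\phi)=(-3,1),\qquad(d_1,d_2)(\ell)=(3,-1).
\]
The lines on $Y$ have class $\phi+\ell$. We take $\bt=0$, and let $\alpha$ be the hyperplane class of $\Pp^3$. It vanishes on $D_2$, so only $I^1$ contributes to \eqref{eqn:main}.

The coefficient $I^1_\phi$ has no polynomial part. If $h$ is the hyperplane class of $D_2$, then $I^2_\ell=z/(h+z)^3$. Formula \eqref{eqn:two}, with the components exchanged, gives
\[
I^1_\ell=(\iota_1)_*\frac{z(3h+z)(3h+2z)(3h+3z)}{(h+z)^3}\bigg|_C
=(\iota_1)_*(6z+15h)=6z\,[C]+45\,\pt .
\]
Inserting this polynomial in \eqref{eqn:J}, we find
\[
\int_{D_1}\alpha\cup I^1_{\phi+\ell}
=\frac1z\Bigl(45\,\langle\alpha,\pt\rangle^{D_1}_{0,\phi}-6\,\langle\alpha,\psi[C]\rangle^{D_1}_{0,\phi}\Bigr).
\]
The first invariant is $1$. For the second, note that $\bM_{0,1}(D_1,\phi)=D_1$ and that $\psi$ is the relative canonical class of the ruling. Since $\alpha\cdot\phi=1$ and $\alpha\cdot C=0$, the divisor equation gives $\psi\cdot C=-C^2=3$. The number of lines on $Y$ is therefore
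\[
45-18=27 .
\]

\appendix
\section{A lemma on smooth divisors}
We prove Lemma \ref{lem:key}. From $f$ and $g$ we build a series on the deformation to the normal cone of $D\subset V$, and compare it with a point on the equivariant cone. The first possible discrepancy is a polynomial in $\lambda$. Its behavior as $\lambda\to\infty$ forces it to vanish.

\subsection{Localization on the deformation to the normal cone}
Let $W$ be the blow-up of $V\times\A^1$ along $D\times\{0\}$, and let $E$ be the exceptional divisor. Let $\GM$ act on $\A^1$ with tangent weight $\lambda$ at the origin. Put
\[
w=\lambda-D .
\]
The fixed locus consists of two parts.
\begin{itemize}
\item The strict transform of $V\times\{0\}$, which we identify with $V$. Its normal bundle has equivariant Chern class $w$.
\item A section of $E\to D$, which we identify with $D$. Its normal bundle is a sum of two line bundles with equivariant Chern classes $-w$ and $\lambda$.
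\end{itemize}
The only complete invariant irreducible curves which are not fixed are the fibers of $E\to D$.

The equivariant cohomology of $W$ is spanned by two kinds of classes. The pullback of $a\in H^*(V)[\lambda]$ restricts to $(a,\iota^*a)$ on the fixed locus. The pushforward from $E$ of $b\in H^*(D)[\lambda]$ restricts to $(\iota_*b,\lambda b)$. Therefore
\begin{equation}\label{eqn:gkm}
H^*_{\GM}(W)=\bigl\{(a,b)\in H^*(V)[\lambda]\oplus H^*(D)[\lambda]\ :\ w\text{ divides }b-\iota^*a\bigr\}.
\end{equation}

We record a vertical curve class of $W$ by $Q^\beta y^j$. Here $\beta$ is its image in $X$, and $j$ is its intersection number with the fixed divisor $V\subset W$. A fiber of $E\to D$ has monomial $y$. A curve of class $\beta$ in the fixed part $D$ has monomial $Q^\beta$. A curve of class $\beta$ in the fixed part $V$ has monomial $Q^\beta y^{-d(\beta)}$.

Choose an integer $A$ such that $|d(\delta)|\le A|\delta|$ on $M$. We work over the monoid of pairs $(\delta,j)\in M\times\Z$ with $j\ge-A|\delta|$. It has the order function $(A+1)|\delta|+j$.

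The evaluation maps for $W$ are proper, because the moduli spaces are proper over $\A^1$. So \eqref{eqn:J} defines a series $J$ for every input with coefficients in $H^*_{\GM}(W)[z]$. Its coefficients lie in $H^*_{\GM}(W)(\!(z^{-1})\!)$. No inverse of $\lambda$ occurs.

Let $J^V$ and $J^D$ be the restrictions of $J$ to the fixed locus. Virtual localization \cite{GP} gives the following three properties, as in \cite{Gi1}, \cite[Theorem 2]{Br} and \cite{FL1}. For $k\ge1$ write
\[
\zeta=w/k,\qquad P_k(z)=(-1)^{k-1}(k-1)!\,k!\,z^{2k-1}.
\]
\begin{enumerate}
\item[(L1)] The coefficients of $J^V$ and $J^D$ are rational functions of $z$. Away from $0$ and $\infty$, those of $J^V$ have poles only at the points $-\lambda/k$. Those of $J^D$ have poles only at the points $\lambda/k$.
\item[(L2)] The principal part of $J^V$ at $z=-\lambda/k$ is
\begin{equation}\label{eqn:recV}
y^k\,\iota_*\left(\frac{\prod_{c=1}^{k-1}(D+c\zeta)}{P_k(-\zeta)}\cdot\frac{J^D|_{z=-\zeta}}{kz+w}\right).
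\end{equation}
The principal part of $J^D$ at $z=\lambda/k$ is
\begin{equation}\label{eqn:recD}
y^k\,\frac{\prod_{c=0}^{k-1}(\lambda-c\zeta)}{P_k(\zeta)}\cdot\frac{\iota^*J^V|_{z=\zeta}}{kz-w}.
\end{equation}
\item[(L3)] The expansions of $J^V$ and $J^D$ at $z=0$ lie on the cones of $V$ and $D$ twisted by their normal bundles in $W$.
\end{enumerate}

We recall where these come from, in order to confirm the constants. Sort the fixed stable maps by the position of the marking $0$. Suppose first that it is at the end of a $k$-fold cover of a fiber of $E\to D$, with nothing else attached there.

If this end lies on the fixed part $D$, then $\psi_0=\zeta$. The automorphism factor $1/k$ and the term $1/(z-\psi_0)$ combine to $1/(kz-w)$. The moving deformations of the cover inside the fiber have Euler class $\prod_{c=1}^k(c\zeta)(-c\zeta)=-wP_k(\zeta)$. The bundle $\sO(E)$ has degree $-k$ on the cover, and its first cohomology has Euler class $\prod_{c=1}^{k-1}(\lambda-c\zeta)$. Restricting $(\ev_0)_*$ to $D$ contributes $-w\lambda$. The sum over everything at the other end of the cover is $\iota^*J^V|_{z=\zeta}$. The product is \eqref{eqn:recD}.

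If the end lies on $V$, then $\psi_0=-\zeta$. The two Euler classes are $wP_k(-\zeta)$ and $\prod_{c=1}^{k-1}(D+c\zeta)$. The marking moves along $D\subset V$, so restricting $(\ev_0)_*$ to $V$ gives $w\,\iota_*$. This yields \eqref{eqn:recV}.

In the remaining case, the marking lies on a stable subcurve mapped to the fixed locus. These terms have poles only at $z=0$. They are twisted invariants, and their input is the input of $J$ plus the sum of the edge terms just computed. This gives (L1) and (L3).

\subsection{A hypergeometric series}
Let $f,g,\gamma$ be as in Lemma \ref{lem:key}. Call $\delta$ \emph{relevant} if $|\delta|<|\gamma|$ or $\delta=\gamma$. We may set all other coefficients of $f$ and $g$ to zero. Then $f$ and $g$ are related at every $\delta$. Writing $d=d(\delta)$, define
\begin{align}
\mathcal I^V(f)&=\sum_{\delta}\sum_{j\ge-d}q^\delta y^j\,
\frac{f_\delta\prod_{-j<c\le d}(D+cz)}{(0)_{d+j}\,(w)_j},\label{eqn:IV}\\
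\mathcal I^D(g)&=\sum_{\delta}\sum_{j\ge0}q^\delta y^j\,
\frac{g_\delta}{(-w)_{d+j}\,(0)_j\,(\lambda)_{-j}}.\label{eqn:ID}
\end{align}
Denote the coefficients by $\mathcal I^V_{\delta,j}$ and $\mathcal I^D_{\delta,j}$.

\begin{lem}\label{lem:cones}
For any $\tilde f\in\cL_V$ and $\tilde g\in\cL_D$, the series $\mathcal I^V(\tilde f)$ and $\mathcal I^D(\tilde g)$ satisfy \textup{(L3)}.
\end{lem}

\begin{proof}
Substitute $q^\delta\mapsto q^\delta y^{-d(\delta)}$ in $\tilde f$. This gives a point on the cone of the fixed part $V$, with its Novikov variables as specified above. By Proposition \ref{prop:modify}(1), so is
\[
\sum_\delta q^\delta y^{-d}(1+y)^{D/z+d}\tilde f_\delta
=\sum_\delta\sum_{j\ge-d}q^\delta y^j\,\frac{\tilde f_\delta\prod_{-j<c\le d}(D+cz)}{(0)_{d+j}} .
\]
The function $(\delta,j)\mapsto j$ is a degree function for the normal bundle $\sO_V(-D)$. Proposition \ref{prop:modify}(2) gives the claim for $\mathcal I^V(\tilde f)$.

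For the fixed part $D$, start from $e^{y/z}\tilde g\in\cL_D$. The functions $d+j$ and $-j$ are degree functions for the two summands of the normal bundle. Proposition \ref{prop:modify}(2) gives the claim for $\mathcal I^D(\tilde g)$.
\end{proof}

\begin{lem}\label{lem:rec}
If $f$ and $g$ are related at every $\delta$, then $\mathcal I=(\mathcal I^V(f),\mathcal I^D(g))$ satisfies \textup{(L1)} and \textup{(L2)}. Moreover, its expansion at $z=\infty$ has coefficients in $H^*_{\GM}(W)$.
\end{lem}

\begin{proof}
Property (L1) is visible in the formulas. For either sign of $d$, the relation \eqref{eqn:related} gives
\begin{align}
\iota^*\mathcal I^V_{\delta,j}&=\frac{g_\delta}{(0)_{d+j}\,(w)_j\,(D)_{-j}}
&&\text{for all }j,\label{eqn:pull}\\
\mathcal I^V_{\delta,j}&=\iota_*\left(\frac{g_\delta\prod_{c=1}^{j-1}(D-cz)}{(0)_{d+j}\,(w)_j}\right)
&&\text{for }j\ge1.\label{eqn:push}
\end{align}
For $d\ge0$, formula \eqref{eqn:push} uses the factor with $c=0$ in \eqref{eqn:IV} and the identity $D\cup f_\delta=\iota_*\iota^*f_\delta$.

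The expansions at $z=\infty$ have coefficients polynomial in $\lambda$. If we set $\lambda=D$, then \eqref{eqn:pull} and $\mathcal I^D_{\delta,j}$ both become
\[
\frac{g_\delta}{(0)_{d+j}\,(0)_j\,(D)_{-j}} .
\]
By \eqref{eqn:gkm}, the expansion of $\mathcal I$ has coefficients in $H^*_{\GM}(W)$.

Next we check \eqref{eqn:recD}. The coefficient $\mathcal I^D_{\delta,j}$ can have a pole at $z=\lambda/k$ only if $j\ge0$ and $d+j\ge k$. The pole comes from the factor $kz-w$ of $(-w)_{d+j}$. At $z=\zeta$ we have $kz=w$ and $\lambda-kz=D$. The other factors then become
\begin{gather*}
\frac{(-w)_{d+j}}{kz-w}=(-1)^{k-1}(k-1)!\,z^{k-1}\,(0)_{d+j-k},\qquad
(0)_j=k!\,z^k\,(w)_{j-k},\\
\frac1{(\lambda)_{-j}}=\frac{\prod_{c=0}^{k-1}(\lambda-cz)}{(D)_{k-j}} .
\end{gather*}
Comparison with \eqref{eqn:pull} for the index $j-k$ gives \eqref{eqn:recD}. In the remaining cases both sides vanish. Indeed, $\iota^*\mathcal I^V_{\delta,j-k}$ is zero if $d+j<k$. If $j<0$, it contains the factor $w-kz$ coming from $1/(w)_{j-k}$.

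Finally we check \eqref{eqn:recV}. The coefficient $\mathcal I^V_{\delta,j}$ can have a pole at $z=-\lambda/k$ only if $j\ge k$ and $d+j\ge0$. We use \eqref{eqn:push}. At $z=-\zeta$ we have $kz=-w$ and $D-kz=\lambda$, so that
\begin{gather*}
\frac{(w)_j}{kz+w}=(-1)^{k-1}(k-1)!\,z^{k-1}\,(0)_{j-k},\qquad
(0)_{d+j}=k!\,z^k\,(-w)_{d+j-k},\\
\prod_{c=1}^{j-1}(D-cz)=\frac{\prod_{c=1}^{k-1}(D-cz)}{(\lambda)_{k-j}} .
\end{gather*}
Comparison with $\mathcal I^D_{\delta,j-k}$ gives \eqref{eqn:recV}. Again both sides vanish in the remaining cases. The coefficient $\mathcal I^D_{\delta,j-k}$ is zero if $j<k$, and it contains the factor $w+kz$ if $d+j<0$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:key}}
Let $\tilde f\in\cL_V$ and $\tilde g\in\cL_D$ have the same polynomial parts as $f$ and $g$. By hypothesis, they agree with $f$ and $g$ in orders less than $|\gamma|$. Put
\[
\varepsilon_V=\tilde f_\gamma-f_\gamma,\qquad\varepsilon_D=\tilde g_\gamma-g_\gamma .
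\]
These are polynomials in $z^{-1}$ without constant term, and they do not involve $\lambda$. In case (1) we know $\varepsilon_V=0$ and must show $\varepsilon_D=0$. In case (2) it is the other way around.

Let $\mathcal I$ be as in Lemma \ref{lem:rec}, and let $\widetilde{\mathcal I}=(\mathcal I^V(\tilde f),\mathcal I^D(\tilde g))$. From now on $d=d(\gamma)$ and $j_0=\max(0,-d)$. Consider the indices $(\delta,j)$ with $\delta$ relevant, ordered lexicographically by $(|\delta|,j)$. Recall that $j$ is bounded below for each $\delta$.

By \eqref{eqn:IV} and \eqref{eqn:ID}, the series $\widetilde{\mathcal I}$ and $\mathcal I$ agree at all indices before $(\gamma,j_0)$. At that index,
\begin{equation}\label{eqn:first}
(\widetilde{\mathcal I}-\mathcal I)_{\gamma,j_0}=
\begin{cases}
\bigl(0,\ \varepsilon_D/(-w)_d\bigr)&\text{in case (1)},\\[2pt]
\bigl(\varepsilon_V/(w)_{-d},\ 0\bigr)&\text{in case (2)}.
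\end{cases}
\end{equation}

Let $J$ be the point on the equivariant cone of $W$ whose polynomial part at $z=\infty$ is that of $\mathcal I$. It exists by the last assertion of Lemma \ref{lem:rec}. Put $\Delta=J-\mathcal I$. Every coefficient of $\Delta$ lies in $z^{-1}H^*_{\GM}(W)[\![z^{-1}]\!]$.

Let $(\delta,j)$ be an index not later than $(\gamma,j_0)$, and suppose that $\Delta$ vanishes at all earlier indices. Both $J$ and $\mathcal I$ satisfy (L1) and (L2). The principal parts in (L2) only involve the earlier indices $(\delta,j-k)$. So the rational function $\Delta_{\delta,j}$ has no pole except at $z=0$. It vanishes at $z=\infty$, and hence equals its principal part at $z=0$.

Both $J$ and $\widetilde{\mathcal I}$ satisfy (L3), by Lemma \ref{lem:cones}. They agree at all earlier indices. Their coefficients at $(\delta,j)$ therefore have the same principal part at $z=0$. We conclude that
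\begin{equation}\label{eqn:Delta}
\Delta_{\delta,j}=\Prin_{z=0}(\widetilde{\mathcal I}-\mathcal I)_{\delta,j}.
\end{equation}
By induction, $\Delta$ vanishes before $(\gamma,j_0)$, and \eqref{eqn:Delta} holds at $(\gamma,j_0)$.

In case (1), equations \eqref{eqn:first} and \eqref{eqn:Delta} give
\[
\Delta_{\gamma,0}=\Bigl(0,\ \Prin_{z=0}\frac{\varepsilon_D}{(-w)_d}\Bigr).
\]
By \eqref{eqn:gkm}, every $z$-coefficient of the second entry is a polynomial in $\lambda$ divisible by $\lambda-D$. On the other hand, it is $O(\lambda^{-d})$ as $\lambda\to\infty$, and $d\ge0$. So it is zero. If $\varepsilon_D$ were nonzero, its most singular term multiplied by the invertible class $(-w)^{-d}$ would survive in the principal part. Thus $\varepsilon_D=0$.

In case (2), we get
\[
\Delta_{\gamma,-d}=\Bigl(\Prin_{z=0}\frac{\varepsilon_V}{(w)_{-d}},\ 0\Bigr).
\]
Every $z$-coefficient of the first entry is a polynomial in $\lambda$. It is $O(\lambda^d)$ with $d<0$, so it is zero. As before, this forces $\varepsilon_V=0$. \qed

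\end{document}
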